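\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\fin}{\mathrm{fin}}

\begin{document}

\title[Complements of one-dimensional sets]{Positive scalar curvature and complements of one-dimensional sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq3$, and let $S\subset\T^n$ be a closed set of covering dimension at most one or a closed orientable surface. We show that $\T^n\setminus S$ carries no complete metric with positive scalar curvature. The torus may be replaced by any Schoen--Yau--Schick manifold, or by any closed aspherical manifold with $n-3$ degree-one classes whose product is non-zero. Nothing is assumed about the position of $S$, and the result fails for general sets of dimension two. The main tool is a dimension descent for complete manifolds which loses no scalar curvature and works in all dimensions.
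\end{abstract}

\maketitle

\section{Introduction}

The torus $\T^n$ has no metric with positive scalar curvature, by theorems of Schoen--Yau and Gromov--Lawson (see \cite{SY79,GL83,SY22}). OpenAI \cite{OA1} has recently extended this to all closed aspherical manifolds. Much less is known about complete open manifolds, because their scalar curvature may be positive and still decay arbitrarily fast. Chen, Chu and Zhu proposed the following test problem.

\begin{question}[\cite{CCZ25}]\label{Q}
Which closed subsets $S$ of a closed aspherical manifold $M$ have the property that $M\setminus S$ carries no complete metric with positive scalar curvature?
\end{question}

For $M=\T^n$ and $S$ finite, non-existence is part of the generalized Geroch theorem, proved by Chodosh and Li \cite{CL24} for $n\leq7$ and by Wang and Zhang \cite{WZ22} for spin manifolds. Gromov and Lawson \cite{GL83} treated subtori. Shi, Wang, Wu and Zhu \cite{SWWZ} considered Schoen--Yau--Schick manifolds of dimension $n\leq7$, and removed submanifolds $S$ with $\dim S\leq1$ or $b_1(S)\leq n-3$. For aspherical manifolds of dimension at most five, punctures are handled in \cite{CCZ23}, and incompressible aspherical submanifolds in \cite{CCZ25} (with a restriction on the codimension when $n=5$).

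In all these results, each component of $S$ carries only a small part of $\pi_1(M)$. The simplest set that carries all of it is the wedge $S$ of the $n$ coordinate circles of $\T^n$, and it poses a new difficulty. Its complement is the interior of a handlebody with handles of index at most $n-2$, whose double has positive scalar curvature. For $n\geq4$ the end has cross-section $\#_n(\mathbb S^1\times\mathbb S^{n-2})$, so it carries uniformly positive scalar curvature. Thus neither the compact parts nor the end are obstructed by themselves. For $n=3$ the complement is an open handlebody of genus three. Even this case was settled only recently, by You and Zhang \cite{YZ26}, after work of Chodosh, Lai and Xu \cite{CLX} under bounded geometry.

In this paper we prove non-existence for all one-dimensional sets, in every dimension. For a group $\Gamma$, let $H_3^\fin(\Gamma)\subset H_3(\Gamma;\Z)$ be the subgroup generated by the images of $H_3(F;\Z)$, where $F$ runs over the finite subgroups of $\Gamma$. We write $u:M\to B\pi_1(M)$ for the classifying map.

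\begin{definition}
A closed connected manifold of dimension $n\geq3$ \emph{has an essential $3$-slice} if some connected oriented finite cover $M$ of it has classes $\alpha_1,\dots,\alpha_{n-3}\in H^1(M;\Z)$ with
\[
u_*\big((\alpha_1\cup\dots\cup\alpha_{n-3})\cap[M]\big)\notin H_3^\fin(\pi_1(M)).
\]
\end{definition}

There are two main families of examples.
\begin{itemize}
\item Schoen--Yau--Schick manifolds, such as $\T^n$. By definition, some class $(\alpha_1\cup\dots\cup\alpha_{n-2})\cap[M]$ is non-spherical, that is, non-zero in $H_2(\pi_1(M))$. The cap product with $\alpha_{n-2}$ vanishes on $H^\fin_3$.
\item Closed aspherical manifolds with $\alpha_1\cup\dots\cup\alpha_{n-3}\neq0$ in an oriented finite cover. This includes all those of dimension three, and all those of dimension four with virtually positive first Betti number.
\end{itemize}

\begin{theorem}\label{Thm: main}
Let $M^n$, $n\geq3$, have an essential $3$-slice. Let $S\subset M$ be the disjoint union of a closed set of covering dimension at most one and a smoothly embedded closed orientable surface (either may be empty or disconnected). Then $M\setminus S$ has no complete metric with positive scalar curvature.

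If in addition $M$ is aspherical, $S\neq\emptyset$ and $\dim S\leq1$, then $M\setminus S$ has no complete metric with nonnegative scalar curvature.
\end{theorem}

\begin{remark}
Both dimension bounds are optimal. For $n=2$, the complement of a wedge of two circles in $\T^2$ is $\R^2$. For $n\geq3$, take a self-indexing Morse function on any closed $M^n$, and let $S$ be the union of the descending manifolds of index at most two. This is a compact set of dimension at most two. Its complement is the interior of a handlebody with handles of index at most $n-3$, so it has a complete metric with uniformly positive scalar curvature by \cite{Gaj87}. For the manifolds above, Theorem \ref{Thm: main} is therefore the best answer to Question \ref{Q} that can be given in terms of $\dim S$.
\end{remark}

Theorem \ref{Thm: main} follows from a homological obstruction which applies to sets of any dimension, and to maps.

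\begin{theorem}\label{Thm: general}
Let $M^n$, $n\geq3$, be closed, connected and oriented, let $\Gamma=\pi_1(M)$, and let $S\subset M$ be closed. Suppose that, on a neighborhood of $S$, the map $u$ factors up to homotopy through a disjoint union $Q$ of aspherical complexes $Q_i$ such that
\begin{equation}\label{star}
\text{every abelian subgroup of $\pi_1(Q_i)$ with cyclic image in $\Gamma$ is cyclic.}
\end{equation}
Let $X^n$ be a complete oriented manifold with positive scalar curvature, and let $f:X\to M$ be proper over $M\setminus S$, of degree $d$ over each component of $M\setminus S$. Then for all $\alpha_1,\dots,\alpha_{n-3}\in H^1(M;\Z)$,
\[
d\cdot u_*\big((\alpha_1\cup\dots\cup\alpha_{n-3})\cap[M]\big)\in H_3^\fin(\Gamma)+\operatorname{im}\big(H_3(Q;\Z)\to H_3(\Gamma;\Z)\big).
\]
\end{theorem}

For example, let $S\subset\T^n$ be a connected subpolyhedron with torsion-free hyperbolic fundamental group. If $\T^n\setminus S$ has a complete metric with positive scalar curvature, then $b_3(\pi_1(S))\geq\binom n3$.

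The same method restricts the topology of ends.

\begin{theorem}\label{Thm: ends}
Let $E^n$ be a complete connected oriented manifold with compact non-empty boundary $N$ and nonnegative scalar curvature. Let $2\leq k\leq\min\{5,n-1\}$ and $\alpha_1,\dots,\alpha_{n-1-k}\in H^1(E;\Z)$. Then $(\alpha_1\cup\dots\cup\alpha_{n-1-k})\cap[N]$ has zero simplicial norm in $H_k(E;\R)$.
\end{theorem}

In particular, let $B$ be a closed oriented manifold of dimension $2\leq k\leq5$ with positive simplicial volume. Then, for every $m\geq0$, the manifold $B\times\T^m\times\R^2$ has no complete metric whose scalar curvature is nonnegative outside a compact set.

These theorems rest on the following descent. A \emph{weighted manifold} is a Riemannian manifold with a smooth function $\phi$. Its weighted scalar curvature is Perelman's
\[
R_\phi=R-2\Delta\phi-|\nabla\phi|^2 .
\]
For a compact set $K\subset X^n$, we denote by $[X]_K\in H_n(X,X\setminus K)$ the fundamental class.

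\begin{theorem}\label{Thm: descent}
Let $X^n$ be a complete oriented weighted manifold, and let $\sigma<R_\phi$ be a continuous function. Let $K\subset X$ be compact, and let $\alpha_1,\dots,\alpha_{n-m}\in H^1(X;\Z)$ with $2\leq m\leq\min\{6,n\}$. Then there are a complete oriented weighted manifold $(Y^m,\phi_Y)$ and an isometric immersion $\iota:Y\to X$ such that
\begin{itemize}
\item $R_{\phi_Y}>\sigma\circ\iota$ on all of $Y$;
\item $K'=\iota^{-1}(K)$ is compact;
\item $\iota_*[Y]_{K'}=(\alpha_1\cup\dots\cup\alpha_{n-m})\cap[X]_K$.
\end{itemize}
\end{theorem}

Our argument needs the classes $\alpha_i$. We do not know whether Theorem \ref{Thm: main} holds for every closed aspherical manifold.

\subsection{Outline of the proof}

\subsubsection{Complete slices}
The usual descent on an open manifold works in a large compact region and uses $\mu$-bubbles \cite{Gro23}. That is not enough here, since compact regions are unobstructed. The slices have to be complete, and they have to remain compact over a given compact set $K$.

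If one minimizes area in a homology class along an exhaustion, there is no evident bound on the number of sheets over $K$. We show in Proposition \ref{Prop: finite} that the behavior far from $K$ can always be chosen so that this number stays bounded. If it could not, every neighborhood of a certain compact space of functions of least gradient would receive odd maps from spheres of all dimensions, against the Borsuk--Ulam theorem.

\subsubsection{Singularities}
In high dimensions the minimizers have singular sets. The ideas of shielding these sets by spare positivity and of steering later slices away from them come from the singular descents of Brendle--Wang \cite{BW26} and Bi--Zhu \cite{BZ26}; see also \cite{SYScube}. Bi \cite{Bi26} does the shielding by blowing up the prescribed mean curvature, and so do we. To handle cuts along global cohomology classes, we filter the singular set and build one barrier for each later cut. The barrier around a subset of codimension $q$ uses a fraction $O(q^{-2})$ of the Dirichlet energy. The sum of these fractions over $q\geq7$ is less than what the stability inequality leaves unused.

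\subsubsection{The three-dimensional slice}
The descent ends with a complete weighted $3$-manifold with $R_\phi>0$. We enclose the part of it lying over $K$ by spheres and tori. Without a weight, such surfaces were found by You and Zhang \cite{YZ26} among level sets of Green functions. We use instead a $\mu$-bubble whose area and volume carry different powers of the weight, a device borrowed from Antonelli and Xu \cite{AX24}, and we choose the weight by a semilinear equation. Filling the tori in two different ways then gives Theorem \ref{Thm: general}.

\medskip

Section \ref{Sec: finite} constructs minimizers of finite multiplicity, and Section \ref{Sec: descent} proves Theorem \ref{Thm: descent}. Section \ref{Sec: separating} produces the enclosing hypersurfaces. Theorems \ref{Thm: main} and \ref{Thm: general} are proved in Section \ref{Sec: main}, and Theorem \ref{Thm: ends} in Section \ref{Sec: ends}.

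\section{Minimizers of finite multiplicity}\label{Sec: finite}

From now on manifolds are oriented and may be disconnected, and homology has integer coefficients. On a weighted manifold and on its hypersurfaces, integrals and perimeters are taken with the weight $e^\phi$ unless the Riemannian measure $dv$ is displayed. We write $\mu=e^\phi dv$ and $\Delta_\phi=\Delta+\langle\nabla\phi,\nabla\cdot\rangle$. For $w>0$,
\begin{equation}\label{change}
R_{\phi+2\log w}=R_\phi-4\Delta_\phi w/w .
\end{equation}

Let $h$ be a smooth function on a weighted manifold of dimension $k+1$. A set $\Omega$ of locally finite perimeter is a \emph{local minimizer} of
\[
\mathcal A_h(\Omega)=P(\Omega)-\int_\Omega h
\]
if no compactly supported modification decreases $\mathcal A_h$. We use the standard compactness, density and regularity theory of such sets (see \cite{Mag12}). The boundary $\Sigma=\partial\Omega$ is the union of a smooth hypersurface $\Sigma_\reg$ and a closed set $\Sigma_\sing$ of Hausdorff dimension at most $k-7$. Here and below, a set of negative dimension is empty. On $\Sigma_\reg$ we have $H+\partial_\nu\phi=h$, where $\nu$ is the outer normal. The second variation and the Gauss equation give
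\begin{equation}\label{stab}
\int_\Sigma 2|\nabla\varphi|^2+R^\Sigma_\phi\varphi^2\geq\int_\Sigma\big(R_\phi+|A|^2+h^2+2\partial_\nu h\big)\varphi^2,\qquad\varphi\in C_c^\infty(\Sigma_\reg).
\end{equation}
If $\Sigma$ is smooth and compact and $\varphi=e^{-\phi/2}\xi$, then integration by parts gives
\begin{equation}\label{unweight}
\int_\Sigma 4|\nabla\varphi|^2+R^\Sigma_\phi\varphi^2=\int_\Sigma\big(4|\nabla\xi|^2+R_\Sigma\xi^2\big)\,dv .
\end{equation}

A smooth map $\theta:Y\to\R/\Z$ defines the infinite cyclic cover
\[
\hat Y=\{(y,s)\in Y\times\R:\ \theta(y)=s\bmod\Z\}
\]
and the function $\hat\theta(y,s)=s$. Functions on $Y$ and their lifts get the same name.

\begin{proposition}\label{Prop: finite}
Let $Y$ be a weighted manifold and $K\subset Y$ a compact set. Let $\theta:Y\to\R/\Z$ and $\chi:Y\to[0,\infty)$ be smooth, with $\theta=1/2$ on $\supp\chi$. Put $h=-\operatorname{sign}(\hat\theta)\chi$. Then there is a local minimizer $\Omega\subset\hat Y$ of $\mathcal A_h$ such that the part of $\Omega\mathbin\triangle\{\hat\theta<0\}$ lying over $K$ is relatively compact.
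\end{proposition}

\begin{proof}
We may assume that $K$ is the closure of an open set. Exhaust $Y$ by smooth open sets $D_1\Subset D_2\Subset\cdots$ with $K\subset D_1$. For $t\in\R$ and a function $u$ of locally bounded variation, put
\[
\mathcal E_t(u)=\int|Du+t\,d\theta|+\int\chi|u| .
\]
We call $(t,u)$ an \emph{$i$-solution} if $u\in BV(D_i)$ and
\[
\mathcal E_t(u)\leq\mathcal E_t(u')+\frac1i\int|u-u'|
\]
whenever $u'-u$ has compact support in $D_i$. Real multiples of $i$-solutions are $i$-solutions.

We will use the truncation argument of Bombieri, De Giorgi and Giusti \cite{BDG}. Let $T$ be the truncation to an interval. The functional $\int|Du|+\int\chi|u-f|$ is the sum of its values on the pairs $(Tu,Tf)$ and $(u-Tu,f-Tf)$. Using $u-Tu+w$ as a competitor for $u$, we see that a minimizing inequality for $u$ implies the same inequality for $Tu$, with $Tf$ in place of $f$. Dividing by the length of the interval and shrinking it, we get the inequality for sublevel and superlevel sets as well.

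\medskip
\noindent{\bf Step 1.} The following two statements hold.
\begin{itemize}
\item[(a)] There are $\delta_0,C>0$, independent of $i$, such that every $i$-solution with $\mu(D_1\cap\{|u|>N\})\leq\delta_0$ satisfies $|u|\leq N+C|t|$ on $K$.
\item[(b)] Let $T$ be the truncation to $[-1,1]$. If $(t_i,u_i)$ are $i$-solutions with $i\to\infty$ and $t_i\to0$, then a subsequence of $Tu_i$ converges in $L^1_{\rm loc}(Y)$ to a local minimizer of $\mathcal E_0$.
\end{itemize}

For (a), cover $K$ by finitely many small balls whose doubles lie in $D_1$, and lift $\theta$ to a real function on each double. There, the sublevel and superlevel sets of $u+t\theta$ minimize perimeter up to an error of $1+\sup_{D_1}\chi$ times the volume of the modification. By the density estimate, such a set misses the ball if its volume in the double is small enough. This gives (a).

For (b), note that $|\mathcal E_{t_i}-\mathcal E_0|\leq C_D|t_i|$ on each fixed compact domain $D$. So on $D$ the function $Tu_i$ minimizes $\mathcal E_0$ among functions with values in $[-1,1]$, up to an error tending to zero. Comparison with a cutoff of $Tu_i$ gives local bounds in $BV$. The usual cut-and-paste argument then shows that limits are local minimizers.

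\medskip

Let $\mathcal V$ be the space of measurable functions $Y\to[-1,1]$ with the $L^1_{\rm loc}$ topology. For $\delta>0$, let $\mathcal U_\delta\subset\mathcal V$ be the set of local minimizers $v$ of $\mathcal E_0$ with $\int_{D_1}|v|\geq\delta$. This set may be empty. It is compact by (b), and it does not contain $0$.

\medskip
\noindent{\bf Step 2.} For each $i$ and each $\eta>0$ there is a continuous odd map
\[
U:\R\times\mathcal V\to L^1(D_i)
\]
such that $(t,U(t,v))$ is always an $i$-solution, and $\|U(0,v)-v\|_{L^1(D_1)}<\eta$ for every local minimizer $v\in\mathcal V$ of $\mathcal E_0$.

\medskip

Let $\Psi(s)=\sqrt{1+s^2}-1$. Let $\omega$ equal $1/i$ on $D_i$ and a large constant $\Lambda$ on $D_{i+1}\setminus D_i$. The functional
\[
u\mapsto\mathcal E_t(u)+\int\omega\,\Psi(u-v),\qquad u\in BV(D_{i+1}),
\]
is coercive and strictly convex. Let $U(t,v)$ be its unique minimizer. It is odd in $(t,v)$ by uniqueness, and continuous by uniqueness and compactness. It gives an $i$-solution because $\Psi$ is $1$-Lipschitz.

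Let $v\in\mathcal V$ be a local minimizer and $u=U(0,v)$. The energy of $v$ on $D_{i+1}$ is bounded independently of $v$. Comparing $u$ with $v$, we find that
\[
e=\int_{D_{i+1}\setminus D_i}|u-v|
\]
tends to zero as $\Lambda\to\infty$, uniformly in $v$. Take a cutoff $\zeta$ equal to $1$ on $D_i$, with compact support in $D_{i+1}$. Put $u_1=\zeta u+(1-\zeta)v$ and $u_2=\zeta v+(1-\zeta)u$. Then
\[
\mathcal E_0(u_1)+\mathcal E_0(u_2)\leq\mathcal E_0(u)+\mathcal E_0(v)+C_ie .
\]
Since $u_1$ is a competitor for $v$, we have $\mathcal E_0(u_2)\leq\mathcal E_0(u)+C_ie$. Since $u_2$ is a competitor for $u$, it follows that $\frac1i\int_{D_i}\Psi(u-v)\leq C_ie$. So it suffices to take $\Lambda$ large.

\medskip
\noindent{\bf Step 3.} The numbers $M_i=\inf\{\|u\|_{L^\infty(K)}:(1,u)\text{ is an $i$-solution}\}$ do not tend to infinity.

\medskip

Suppose that they do. Let $0<\delta<\delta_0$. If $\mu(D_1\cap\{u\neq0\})>\delta$, let $N_\delta(u)$ be the unique $N>0$ with
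\[
\int_{D_1}\min\{|u|/N,1\}=\delta .
\]
Otherwise put $N_\delta(u)=0$. The function $N_\delta$ is even, and it is continuous on the open subset of $L^1(D_1)$ where it is positive. By (a), every $i$-solution satisfies
\begin{equation}\label{tsmall}
(M_i-C)|t|\leq N_\delta(u).
\end{equation}

We claim that for every $p\geq0$, every $\delta\in(0,\delta_0)$ and every neighborhood $\mathcal O$ of $\mathcal U_\delta$ in $\mathcal V$, there is a continuous odd map $\mathbb S^{p-1}\to\mathcal O$. For $p=0$ the sphere is empty and there is nothing to prove.

Assume the claim for $p$, and let $\delta$ and $\mathcal O$ be given. By \eqref{tsmall} and (b), we can fix $i$ so large that $M_i>C$ and
\[
T\big(u/N_\delta(u)\big)\in\mathcal O
\]
for every $i$-solution $(t,u)$ with $N_\delta(u)>0$. Here functions on $D_i$ are extended by zero. Pick $\delta'\in(\delta,\delta_0)$, and take $U$ from Step 2 with $\eta=\delta'-\delta$. Then
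\[
\mathcal O'=\Big\{v\in\mathcal V:\ \int_{D_1}\min\{|U(0,v)|,1\}>\delta\Big\}
\]
is a neighborhood of $\mathcal U_{\delta'}$. By induction there is a continuous odd map $F:\mathbb S^{p-1}\to\mathcal O'$. For $(x,t)\in\mathbb S^p\subset\R^p\times\R$, put
\[
u_{x,t}=U\big(t,\,|x|F(x/|x|)\big),
\]
where the second argument is $0$ if $x=0$. We have $N_\delta(u_{x,t})>0$. For $t\neq0$ this follows from \eqref{tsmall}, and for $t=0$ from the definition of $\mathcal O'$. Hence $(x,t)\mapsto T(u_{x,t}/N_\delta(u_{x,t}))$ is a continuous odd map $\mathbb S^p\to\mathcal O$. This proves the claim.

Now fix $\delta$. Since $\mathcal U_\delta$ is compact and misses $0$, finitely many continuous linear functionals have no common zero on a neighborhood $\mathcal O$ of it. They define an odd map from $\mathcal O$ to a sphere of fixed dimension. For large $p$ the claim contradicts the Borsuk--Ulam theorem.

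\medskip
\noindent{\bf Step 4.} Construction of $\Omega$.

\medskip

By Step 3, for infinitely many $i$ there are $i$-solutions $(1,u_i)$ with $|u_i|\leq C'$ on $K$. Over $D_i$, the function $\hat u_i=u_i+\hat\theta$ minimizes
\[
\int|D\hat u|+\int\chi|\hat u-\hat\theta|
\]
under compactly supported perturbations $\psi$, up to the error $\frac1i\int|\psi|$. To see this, choose $l$ so large that $\supp\psi$ embeds in the $l$-fold cyclic cover of $Y$. Average $\psi$ over the deck group of that cover, use the result as a perturbation of $u_i$, and apply convexity.

By truncation, $\Omega_i=\{\hat u_i<0\}$ minimizes
\[
P(\Omega)+\int_{\Omega\triangle\{\hat\theta<0\}}\chi
\]
over $D_i$, up to $1/i$ times the volume of the modification. This functional has the same variations as $\mathcal A_h$. A subsequence of the $\Omega_i$ therefore converges to a local minimizer $\Omega$ of $\mathcal A_h$. Over $K$, the set $\Omega$ differs from $\{\hat\theta<0\}$ only where $|\hat\theta|\leq C'$.
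\end{proof}

\section{Proof of Theorem \ref{Thm: descent}}\label{Sec: descent}

\begin{definition}
A \emph{barrier} with \emph{cost} $c$ is a continuous function $\chi:Y\to[0,\infty]$ which is locally Lipschitz on $\{\chi<\infty\}$ and satisfies
\[
2|\nabla\chi|\leq\chi^2+c
\]
almost everywhere on that set, where $c:Y\to[0,\infty)$ is continuous. It \emph{shields} a set $Z$ if $\chi=\infty$ on a neighborhood of $\overline Z$.
\end{definition}

Barriers lift to covers and restrict to submanifolds with the same cost. A sum of two barriers is a barrier, with the sum of the costs.

\begin{lemma}\label{Lem: cut}
Let $Y$ be a weighted manifold, $K\subset Y$ compact, $\theta:Y\to\R/\Z$ smooth, and $\ve$ a positive continuous function. Let $\chi$ be a barrier with cost $c$ that shields $Z$, and suppose $\theta\neq0$ on $\supp\chi$. Then there are a smooth function $h$ on $\hat Y$ and a local minimizer $\Omega$ of $\mathcal A_h$, with boundary $\Sigma$, such that
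\begin{itemize}
\item[(i)] $\Omega\mathbin\triangle\{\hat\theta<0\}$ is relatively compact over $K$;
\item[(ii)] $\Omega=\{\hat\theta<0\}$ over a neighborhood of $\overline Z$, so that no point of $\Sigma$ lies over $\overline Z$;
\item[(iii)] for all $\varphi\in C_c^\infty(\Sigma_\reg)$,
\[
\int_\Sigma2|\nabla\varphi|^2+R^\Sigma_\phi\varphi^2\geq\int_\Sigma(R_\phi-c-\ve)\varphi^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Cover $\overline Z$ by a locally finite family of small geodesic balls $B\subset\{\chi=\infty\}$. On each of them take a smooth vector field $\xi_B$ of length at most one which is the outer normal on $\partial B$.

Let $\tau$ be a positive $\frac12$-Lipschitz function. Then $\min\{\chi,1/\tau\}$ is a finite barrier with cost $c$. Take $\tau$ small enough, and smooth this barrier by local mollification. We get a smooth finite barrier $\tilde\chi$ with cost $c+\ve$, such that $\theta\neq0$ on $\supp\tilde\chi$ and $\tilde\chi>\Div_\phi\xi_B$ on each $B$.

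On $\{\theta\neq0\}$, regard $\theta$ as a function with values in $(0,1)$. By interpolation with the constant $1/2$, we may assume that $\theta=1/2$ on $\supp\tilde\chi$. This changes neither $\hat Y$ nor $\{\hat\theta<0\}$. Proposition \ref{Prop: finite}, applied to $\tilde\chi$, now gives (i), and \eqref{stab} gives (iii).

If a lift of $B$ lies in $\{\hat\theta<0\}$, then the divergence theorem on this lift yields
\[
\mathcal A_h(\Omega\cup B)-\mathcal A_h(\Omega)\leq\int_{B\setminus\Omega}(\Div_\phi\xi_B-\tilde\chi).
\]
So the lift is contained in $\Omega$. The same argument for the complement shows that the other lifts miss $\Omega$. This is (ii).
\end{proof}

\begin{lemma}\label{Lem: Hardy}
Let $\Sigma^k$ be the boundary of a local minimizer of $\mathcal A_h$ in a weighted manifold $Y$. Let $F\subset Y$ be a closed set of Hausdorff dimension at most $k-q$, where $q\geq7$, and put $s=1/(q-3)$. Let $V$ be an open neighborhood of $F$, and $\ve$ a positive continuous function. Then there are an open set $Z\supset F$, a function $\chi:Y\to[0,\infty]$ supported in $V$ and infinite near $\overline Z$, and a smooth function $\psi\geq1$, with the following properties.
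\begin{itemize}
\item[(i)] On every smooth hypersurface $Y'\subset Y$, the function $\chi$ is a barrier with cost
\[
c=\tfrac43s^2b^2+4sb,\qquad\text{where } b=|\nabla^{Y'}\log\psi| .
\]
\item[(ii)] For $Y'=\Sigma_\reg$ and all $\varphi\in C_c^\infty(\Sigma_\reg)$,
\[
\int_\Sigma c\,\varphi^2\leq\int_\Sigma\tfrac{16}3s^2|\nabla\varphi|^2+\ve\varphi^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
If $F$ is empty, take $Z=\emptyset$, $\chi=0$ and $\psi=1$. Otherwise $k\geq q$. Put
\[
\beta=k-\tfrac94,\qquad\gamma=q-\tfrac52,\qquad\Lambda=\frac3{2s}.
\]
Then $\beta-\gamma>\dim F$ and $s\gamma>1$.

Let $d$ be the distance in $Y$ from a point $x$, and let $G=(d^2+r^2)^{-\beta/2}$. The mean curvature of $\Sigma_\reg$ is bounded on compact subsets of $Y$. So $\Delta_\phi d^2=2k+O(d)$ on $\Sigma_\reg$ near $x$, and hence
\[
-\Delta_\phi G\geq\beta\big(\tfrac14-O(d)\big)(d^2+r^2)^{-\beta/2-1},\qquad|\nabla G|\leq\beta d\,(d^2+r^2)^{-\beta/2-1}.
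\]
Thus $-\Delta_\phi G\geq\Lambda|\nabla G|$ for $d\leq\rho$, where $\rho>0$ is uniform for $x$ in a compact set. Multiply $G$ by a cutoff that is supported in $B(x,\rho)$ and equals $1$ on $B(x,\rho/2)$. The result $G_{x,r}$ satisfies
\[
-\Delta_\phi G_{x,r}\geq\Lambda|\nabla G_{x,r}|-C\quad\text{on }\Sigma_\reg,
\]
where $C$ is independent of $r$ and uniform for $x$ in the compact set.

Write $F$ as a locally finite union of compact sets. Fix $\rho$ for each of them so that their $\rho$-neighborhoods are relatively compact and locally finite. Cover each compact set by finitely many balls $B(x_l,r_l)$ centered on it, with $\sum r_l^{\beta-\gamma}$ very small. Define
\[
\psi=1+\sum_lr_l^{\beta-\gamma}G_{x_l,r_l},\qquad\chi^0=(\psi^s-2)_+ .
\]
On $B(x_l,3r_l)$ we have $\psi\geq10^{-\beta/2}r_l^{-\gamma}$. Since $s\gamma>1$, small enough sums ensure that $\supp\chi^0\subset V$ and
\begin{equation}\label{psi}
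-\Delta_\phi\psi\geq\Lambda|\nabla\psi|-\ve\ \text{ on }\Sigma_\reg,\qquad\chi^0\geq2\pi/r_l\ \text{ on }B(x_l,3r_l).
\end{equation}

Let $d_l$ be the distance from $x_l$. Put
\[
\chi_l=\frac\pi{r_l}\tan\frac{\pi(3r_l-d_l)}{2r_l}\qquad\text{for }2r_l<d_l<3r_l,
\]
and extend $\chi_l$ by $\infty$ inside and by $0$ outside. Then $2|\nabla\chi_l|\leq\chi_l^2+\pi^2/r_l^2$. So $\chi^1=\max_l\chi_l$ satisfies $2|\nabla\chi^1|\leq(\chi^1)^2+\frac14(\chi^0)^2$. Let $\chi=\chi^0+\chi^1$ and $Z=\bigcup_lB(x_l,r_l)$. On $Y'$ we have $|\nabla\chi^0|\leq s(\chi^0+2)b$, and therefore
\[
2|\nabla\chi|-\chi^2\leq2sb\chi^0+4sb-\tfrac34(\chi^0)^2\leq\tfrac43s^2b^2+4sb .
\]
This proves (i).

The ground state inequality for the positive function $\sqrt\psi$, together with \eqref{psi}, gives
\[
\int_\Sigma4|\nabla\varphi|^2\geq\int_\Sigma\Big(b^2-\frac{2\Delta_\phi\psi}\psi\Big)\varphi^2\geq\int_\Sigma(b^2+2\Lambda b-2\ve)\varphi^2 .
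\]
Multiplying by $\frac43s^2$ proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: descent}]
A \emph{$j$-system} consists of a complete weighted manifold $Y^{m+j}$, a continuous function $\sigma$ on $Y$, smooth maps $\theta_1,\dots,\theta_j:Y\to\R/\Z$, open sets $Z_0=\emptyset,Z_1,\dots,Z_j$, and barriers $\chi_i$ with costs $c_i$ shielding $Z_i$, such that
\begin{gather}
\supp\chi_i\cap\{\theta_i=0\}\subset Z_{i-1}\qquad(1\leq i\leq j),\label{nest}\\
R_\phi>\sigma+c_1+\dots+c_j\qquad\text{on }Y\setminus Z_j.\label{reserve}
\end{gather}
The data of the theorem form an $(n-m)$-system, with $[\theta_i]=\alpha_i$, $Z_i=\emptyset$ and $\chi_i=c_i=0$. In a $0$-system we have $R_\phi>\sigma$ everywhere.

Let a $j$-system with $j\geq1$ and a compact set $K\subset Y$ be given. Let $\hat Y$ be the cover defined by $\theta_1$. We will construct a $(j-1)$-system on a properly embedded hypersurface $Y'\subset\hat Y$, with the pullbacks of $\sigma$ and of the classes $[\theta_2],\dots,[\theta_j]$. The hypersurface will be compact over $K$ and will represent $\pm[\theta_1]\cap[Y]_K$. The theorem then follows by induction and a choice of orientation. Put $k=m+j-1$.

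\medskip
\noindent{\bf Step 1.} The cut.

\medskip

Choose a positive continuous function $\ve$ such that \eqref{reserve} still holds with $\sigma+(j+1)\ve$ in place of $\sigma$. By \eqref{nest}, $\theta_1\neq0$ on $\supp\chi_1$. Apply Lemma \ref{Lem: cut} to $\theta_1,\chi_1,Z_1$ and a compact neighborhood $K^+$ of $K$. We obtain $\Sigma=\partial\Omega\subset\hat Y$. Lift all the data to $\hat Y$, so that $\Sigma\cap\overline{Z_1}=\emptyset$.

\medskip
\noindent{\bf Step 2.} New barriers.

\medskip

Put $F_j=\Sigma_\sing$. For $i=j,j-1,\dots,2$ in turn, we perturb $\theta_i$ and then put
\[
F_{i-1}=F_i\cap\{\theta_i=0\}.
\]
The perturbation is $\theta_i+y\eta$ with $y\in[-1,1]$, where $\eta$ is a small positive smooth function. Since $\theta_i\neq0$ on the closed set $\supp\chi_i\setminus Z_{i-1}$, we can choose $\eta$ so that \eqref{nest} is preserved. The perturbed zero sets are locally level sets of the smooth function $-\theta_i/\eta$. By Eilenberg's inequality, for almost every $y$ we have $\dim F_{i-1}\leq\dim F_i-1$. Thus
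\[
\dim F_i\leq k-q_i,\qquad q_i=7+j-i .
\]
In particular $F_1=\emptyset$, because $k-q_1=m-7<0$.

Put $Z_1'=\emptyset$. For $i=2,\dots,j$ in turn, apply Lemma \ref{Lem: Hardy} to $F_i$, $q_i$ and
\[
V=\{\theta_i\neq0\}\cup Z'_{i-1},
\]
which is a neighborhood of $F_i$. We obtain $Z_i'$, $\chi_i'$ and costs $c_i'$, and these satisfy \eqref{nest}. In all cases, including $j=1$, we have $\Sigma_\sing\subset Z_j'$.

\medskip
\noindent{\bf Step 3.} The new weight.

\medskip

We have $\frac{16}3\sum_{q\geq7}(q-3)^{-2}<\frac{16}9<2$. Adding Lemma \ref{Lem: cut}(iii) and the $j-1$ inequalities from Lemma \ref{Lem: Hardy}(ii), we get
\[
\int_\Sigma4|\nabla\varphi|^2+R^\Sigma_\phi\varphi^2\geq\int_\Sigma\Big(R_\phi-c_1+\sum_{i=2}^jc_i'-j\ve\Big)\varphi^2
\]
for all $\varphi\in C_c^\infty(\Sigma_\reg)$. Replace the function in parentheses by a smooth one that is smaller by at most $\ve$. A nonnegative Schr\"odinger operator has a positive supersolution on each component; see \cite{FCS}, whose argument does not use completeness. By \eqref{change}, there is a weight $\phi'$ on $\Sigma_\reg$ with
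\[
R^\Sigma_{\phi'}\geq R_\phi-c_1+\sum_{i=2}^jc_i'-(j+1)\ve .
\]
Hence
\begin{equation}\label{newreserve}
R^\Sigma_{\phi'}>\sigma+\sum_{i=2}^j(c_i+c_i')\qquad\text{on }\Sigma_\reg\setminus Z_j .
\end{equation}

\medskip
\noindent{\bf Step 4.} Smoothing.

\medskip

Choose an open neighborhood $O$ of $\Sigma_\sing$ which is relatively compact over $K^+$ and satisfies $\overline O\subset Z_j'\setminus\overline{Z_1}$. Take a smooth defining function of $\Omega$ on $\hat Y\setminus\Sigma_\sing$, cut it off near $\Sigma_\sing$, and make it transverse to zero by a perturbation inside $O$. This gives a domain with smooth boundary $Y'$ which agrees with $\Omega$ outside $O$. No curvature bound is needed in $O$.

The hypersurface $Y'$ is properly embedded, so it is complete. By Lemma \ref{Lem: cut}(i), it is compact over $K$, and over $K^+$ it differs from a regular level of $\hat\theta_1$ by the boundary of a compact chain. So it represents $\pm[\theta_1]\cap[Y]_K$.

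Give $Y'$ a smooth weight that equals $\phi'$ near the closed set $Y'\setminus Z_j'$. For $i=2,\dots,j$, restrict to $Y'$ the maps $\theta_i$, the sets $Z_i\cup Z_i'$ and the barriers $\chi_i+\chi_i'$, and lower the indices by one. Condition \eqref{nest} holds because $Y'$ misses $Z_1$. Condition \eqref{reserve} follows from \eqref{newreserve}. This is the required $(j-1)$-system.
\end{proof}

\section{Enclosing hypersurfaces}\label{Sec: separating}

We first recall the shielding function of Lesourd, Unger and Yau \cite{LUY}. Let $Y$ be complete and connected, with $R_\phi>0$ outside a compact set $K_1$. Take a smooth proper function $\rho$, bounded below, with $|\nabla\rho|\leq1$ and $\rho<0$ on $K_1$. Let $\eta\geq0$ be a small non-zero bump function supported in $[0,1]$, and solve
\[
2\beta'=\beta^2+\eta,\qquad\beta=0\ \text{ on }(-\infty,0].
\]
The solution blows up at a finite value, which we may assume to be a regular value of $\rho$. Extend $\beta$ by $\infty$ beyond this value. Then $\chi=\beta\circ\rho$ is a barrier that vanishes near $K_1$ and is infinite outside a compact set. Its cost $\eta\circ\rho$ is less than $R_\phi$ wherever $R_\phi>0$. We call $\chi$ an \emph{outer barrier} for $K_1$.

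For $k\geq3$ the next proof uses the following theorem of OpenAI \cite[Theorem 1.1]{OA2}: every closed connected oriented Riemannian $k$-manifold $\Sigma$ satisfies
\begin{equation}\label{OA}
\|\Sigma\|\leq C_k\int_\Sigma\max\{-R,0\}^{k/2}\,dv ,
\end{equation}
where $\|\Sigma\|$ is the simplicial volume. Theorems \ref{Thm: main} and \ref{Thm: general} need only $k=2$ and do not depend on \eqref{OA}.

\begin{proposition}\label{Prop: enclose}
Let $Y^{k+1}$, $2\leq k\leq5$, be a complete weighted manifold with $R_\phi>0$ outside a compact set, and let $\delta>0$. Then every compact set lies in the interior of a smooth compact domain $\Omega$ with $\|\partial\Omega\|<\delta$. If $k=2$, we may take $\partial\Omega$ to be a union of spheres and tori.
\end{proposition}

\begin{proof}
We may assume that $Y$ is connected and non-compact. Let $K_0$ be a smooth compact domain containing the given set, with $R_\phi>0$ on $E=\overline{Y\setminus K_0}$. Put $a=2/k$.

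\medskip
\noindent{\bf Step 1.} Choice of the weight.

\medskip

For $\ve>0$, let $w$ minimize
\[
\int_E4|\nabla w|^2+\frac\ve{1+a}\,e^{a\phi}|w|^{2+2a}
\]
among functions in $W^{1,2}_{\rm loc}(E)$ that equal $1$ on $\partial K_0$. Call the minimum $J(\ve)$. A minimizer with $0\leq w\leq1$ exists by the direct method. It solves $4\Delta_\phi w=\ve e^{a\phi}w^{1+2a}$, so it is positive and smooth. By \eqref{change}, the weight $\phi'=\phi+2\log w$ satisfies
\[
R_{\phi'}=R_\phi-\ve e^{a\phi'} .
\]
Put $I_\ve=\int_Ee^{(1+a)\phi'}dv$. Using $w$ as a competitor for the parameter $\ve/2$, we get
\[
\frac{\ve I_\ve}{2(1+a)}\leq J(\ve)-J(\ve/2).
\]
Since $J$ is monotone and nonnegative, it follows that
\begin{equation}\label{small}
\ve I_\ve\to0\qquad\text{as }\ve\to0 .
\end{equation}

\medskip
\noindent{\bf Step 2.} The $\mu$-bubble.

\medskip

Fix $\kappa_0>0$, independent of $\ve$, with $\kappa_0e^{a\phi}>H+\partial_\nu\phi$ on $\partial K_0$. The same inequality holds for $\phi'$, since $w=1$ and $\partial_\nu w\leq0$ there. By completeness there is a smooth compactly supported function $\kappa:E\to[0,\kappa_0]$ with $\kappa=\kappa_0$ on $\partial K_0$ and $|\nabla\kappa|\leq\ve$. Let $\chi$ be an outer barrier for $K_0\cup\supp\kappa$ with respect to the weight $\phi$, and put
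\[
h=\kappa e^{a\phi'}-\chi .
\]
Using the weight $\phi'$, minimize $P(\Omega)-\int_{\Omega\setminus K_0}h$ over sets with $K_0\subset\Omega\Subset\{\chi<\infty\}$. We have $h>H+\partial_\nu\phi'$ on $\partial K_0$, and $h\to-\infty$ at the outer boundary. So a minimizer exists, and its boundary $\Sigma$ is smooth and disjoint from $K_0$ (see \cite{Gro23,CL24}). Comparison with $K_0$ gives
\begin{equation}\label{area}
\int_\Sigma e^{\phi'}dv\leq\int_{\partial K_0}e^\phi dv+\kappa_0I_\ve .
\end{equation}

Put $p=\partial_\nu\phi'$. Near $\supp\kappa$ we have $\chi=0$, and $|A|^2\geq(h-p)^2/k$. Since $2a=4/k$,
\[
|A|^2+2\partial_\nu h\geq\frac{(h-p)^2}k+2ahp-2\ve e^{a\phi'}=\frac{(h+p)^2}k-2\ve e^{a\phi'} .
\]
Away from $\supp\kappa$ we have $R_\phi+h^2+2\partial_\nu h\geq0$. So \eqref{stab} and \eqref{unweight} imply
\[
\int_\Sigma\big(4|\nabla\xi|^2+R_\Sigma\xi^2\big)dv\geq-\int_\Sigma W\xi^2dv,\qquad W=3\ve e^{a\phi'},
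\]
for all smooth $\xi$. By \eqref{small} and \eqref{area},
\[
\int_\Sigma W^{k/2}dv=(3\ve)^{k/2}\int_\Sigma e^{\phi'}dv\to0\qquad\text{as }\ve\to0 .
\]

\medskip
{\it Case 1. $k=2$.} Take $\xi$ to be the characteristic function of a component. For small $\ve$, the Gauss--Bonnet formula shows that every component has Euler characteristic greater than $-2$. So it is a sphere or a torus.

\medskip
{\it Case 2. $k\geq3$.} Since $4(k-1)/(k-2)\geq4$, H\"older's inequality bounds the Yamabe constant of each component $\Sigma_0$ from below by $-\|W\|_{L^{k/2}(\Sigma_0,dv)}$. Apply \eqref{OA} to a Yamabe minimizer on each component and sum. This gives $\|\Sigma\|\leq C_k\int_\Sigma W^{k/2}dv$, which tends to zero.
\end{proof}

We also need a weighted version of a classical fact of Schoen--Yau and Gromov--Lawson.

\begin{lemma}\label{Lem: groups}
Let $Y^3$ be a complete connected weighted manifold with $R_\phi>0$, and let $G\subset\pi_1(Y)$ be a finitely generated subgroup. Then every abelian subgroup of $G$ is cyclic, and $H_3(G)=H_3^\fin(G)$.
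\end{lemma}

\begin{proof}
We first show that $H_2(Y)$ is generated by spheres. Every class is dual to a map $\theta:Y\to\R/\Z$ that equals $1/2$ outside a compact set $K_1$. Let $\chi$ be an outer barrier for $K_1$, with cost $c<R_\phi$. It shields the complement $Z$ of a compact set $K$. Lemma \ref{Lem: cut}, with $\ve<R_\phi-c$, gives a compact surface whose projection represents the class. By (iii) of that lemma and \eqref{unweight}, each component has positive Euler characteristic.

This applies to every cover of $Y$. Since $H_2$ of a space maps onto $H_2$ of its fundamental group, $\pi_1(Y)$ contains no fundamental group of a closed orientable surface of positive genus.

By Scott's core theorem \cite{Sco73}, $G$ is the fundamental group of a compact orientable $3$-manifold. By the prime decomposition and the loop theorem, it is a free product of
\begin{itemize}
\item a free group;
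\item finite fundamental groups of closed $3$-manifolds;
\item infinite fundamental groups of compact irreducible $3$-manifolds with incompressible or empty boundary.
\end{itemize}
A factor of the last kind contains a surface group. This is clear if the boundary is non-empty, and otherwise it follows from the virtual Haken theorem \cite{Ago13}. So there is no such factor. The finite factors act freely on $\mathbb S^3$, so their abelian subgroups are cyclic. Both assertions follow.
\end{proof}

\section{Proof of Theorems \ref{Thm: main} and \ref{Thm: general}}\label{Sec: main}

\begin{proof}[Proof of Theorem \ref{Thm: general}]
Write $z=u_*((\alpha_1\cup\dots\cup\alpha_{n-3})\cap[M])$. Using a mapping cylinder, regard $Q$ as a subspace of $B\Gamma$. After a homotopy, $u$ maps an open neighborhood $U$ of $S$ into $Q$. The set $K=f^{-1}(M\setminus U)$ is compact, and $f_*[X]_K=d[M]$ in $H_n(M,U)$.

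Apply Theorem \ref{Thm: descent} with $m=3$, $\phi=0$, $\sigma=0$ and the classes $f^*\alpha_i$. We get a complete weighted $3$-manifold $\iota:Y\to X$ with positive weighted scalar curvature. By Proposition \ref{Prop: enclose}, the compact set $\iota^{-1}(K)$ lies in the interior of a compact domain $\Omega\subset Y$ bounded by spheres and tori. The map
\[
\Phi=u\circ f\circ\iota:(\Omega,\partial\Omega)\to(B\Gamma,Q)
\]
represents the image of $dz$ in $H_3(B\Gamma,Q)$.

We close up $\Omega$ in two ways. In both, the boundary spheres are filled with balls. Let $T$ be a boundary torus of a component $\Omega_0$, and let $G$ be the image of $\pi_1(\Omega_0)$ in the fundamental group of the component of $Y$ containing $\Omega_0$. By Lemma \ref{Lem: groups}, $\pi_1(T)$ has cyclic image in $G$, and hence in $\Gamma$. By \eqref{star}, it also has cyclic image in the fundamental group of the relevant component $Q_i$. Any homomorphism from $\Z^2$ to a cyclic group kills a primitive element. So we can attach along $T$ a solid torus $V_T$ whose meridian dies in $G$, or a solid torus $V_T'$ whose meridian dies in $\pi_1(Q_i)$.

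Let $\Omega_1$ be the closed manifold obtained with the fillings $V_T$. Then $\Phi$ extends over $\Omega_1$. On each component the extension factors up to homotopy through $BG$. By Lemma \ref{Lem: groups}, its class $z_1$ lies in $H_3^\fin(\Gamma)$.

Let $\Omega_2$ be obtained with the fillings $V'_T$. Since the $Q_i$ are aspherical, $\Phi$ extends over $\Omega_2$ with the balls and solid tori mapped into $Q$. Its class $z_2$ has the same image as $dz$ in $H_3(B\Gamma,Q)$. So $dz-z_2$ comes from $H_3(Q)$.

Finally, $z_2-z_1$ is a sum of classes represented by $3$-spheres and by the manifolds $V_T\cup_TV_T'$. These have cyclic fundamental groups. Since $H_3(\Z)=0$, we get $z_2-z_1\in H_3^\fin(\Gamma)$. The theorem follows from
\[
dz=(dz-z_2)+(z_2-z_1)+z_1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: main}]
The hypothesis on $S$ passes to finite covers. So we may assume that $M$ is oriented and that $z\notin H_3^\fin(\Gamma)$ for some choice of the $\alpha_i$. We apply Theorem \ref{Thm: general} to the inclusion $M\setminus S\to M$. It suffices to find $Q$ satisfying \eqref{star} such that $H_3(Q)$ maps into $H_3^\fin(\Gamma)$. The two parts of $S$ can be treated separately.

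\medskip
{\it Case 1. The part of dimension at most one.} It is covered by finitely many arbitrarily small open subsets of $M$, no three of which meet. Let $U$ be their union and $Q$ their nerve, which is a graph. Map the vertices of $Q$ to points of the corresponding sets, and the edges to short geodesics. The composition $U\to Q\to M$ is close to the inclusion, hence homotopic to it. The fundamental groups of the components of $Q$ are free, and $H_3(Q)=0$.

\medskip
{\it Case 2. A component of the surface.} Use a tubular neighborhood. For a sphere, take $Q_i$ to be a point. For genus at least two, take $Q_i$ to be the surface itself. For a torus, take $Q_i=BA$, where $A$ is the image of its fundamental group in $\Gamma$. Then \eqref{star} holds because $A\subset\Gamma$. The group $A$ is $\Z^2$, $\Z\times\Z/l$ or finite, and in each case $H_3(A)=H_3^\fin(A)$.

\medskip

This proves the first assertion. Now let $M$ be aspherical, $S\neq\emptyset$ and $\dim S\leq1$. Since $\dim S\leq n-2$, the preimage of $S$ does not separate the universal cover of $M$. So $M\setminus S$ is connected and non-compact, and $\pi_1(M\setminus S)$ maps onto $\Gamma$.

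Suppose that $M\setminus S$ has a complete metric with nonnegative scalar curvature. By the first assertion and Kazdan's theorem \cite{Kaz82}, this metric is Ricci-flat. By a theorem of Anderson \cite{And90}, finitely generated subgroups of $\pi_1(M\setminus S)$ then have polynomial growth of degree at most $n-1$. The same holds for $\Gamma$, which is therefore virtually nilpotent \cite{Gro81}. But the Hirsch length of $\Gamma$ equals its cohomological dimension $n$, so its growth has degree at least $n$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{Thm: ends}}\label{Sec: ends}

\begin{proof}[Proof of Theorem \ref{Thm: ends}]
Since $N\neq\emptyset$, the Dirichlet Laplacian of $E$ has a Green function. Adding $1$ to the Green potential of a sufficiently small positive function, we get $w>0$ with $\Delta w<0$. By \eqref{change}, the weight $\phi=2\log w$ has $R_\phi>0$.

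Let $X$ be the double of $E$. Smooth the metric and the weight inside a compact collar $K$ of $N$, and extend the $\alpha_i$ by the folding map. Choose a continuous function $\sigma<R_\phi$ on $X$ that vanishes outside $K$. Theorem \ref{Thm: descent} with $m=k+1$ gives $\iota:Y\to X$, where $Y$ is complete and has positive weighted scalar curvature outside the compact set $\iota^{-1}(K)$.

By Proposition \ref{Prop: enclose}, this set lies in the interior of a compact domain $\Omega$ with $\|\partial\Omega\|$ as small as we like. Apply the connecting homomorphism
\[
H_{k+1}(X,X\setminus K)\to H_k(X\setminus K)\cong H_k(E)\oplus H_k(E)
\]
to $\iota_*[\Omega,\partial\Omega]$. It shows that the components of $\partial\Omega$ mapped into the first copy of $E$ represent $\pm(\alpha_1\cup\dots\cup\alpha_{n-1-k})\cap[N]$. The simplicial norm of this class is thus at most $\|\partial\Omega\|$, and so it is zero.
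\end{proof}

\end{document}
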